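\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rque}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Ap}{\mathbb A^{p\infty}}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gH}{\mathfrak H}
\newcommand{\rH}{\mathrm H}
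\newcommand{\rf}{\mathrm f}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[N\'eron periods and the symmetric square]{N\'eron periods and the Tamagawa number conjecture for symmetric squares over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a semistable modular elliptic curve over a totally real field of arbitrary degree, with multiplicative reduction above a prime $p$. Under assumptions on $p$ and $E[p]$, we show that the product of two complementary cohomological periods of the associated Hilbert newform equals, up to a $p$-adic unit, the product of the covolumes of the N\'eron lattices of $E$. The main new ingredient is a congruence between theta constants of abelian varieties having different CM types. As an application we prove the $p$-part of the Tamagawa number conjecture for the symmetric square of $E$, with its motivic period.
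\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction.}

\subsection{Statement of the main results.}

Let $F$ be a totally real field of degree $d\geq2$ and $\Sigma$ its set of real embeddings. Let $E$ be a semistable elliptic curve over $F$ of conductor $\gn$. We assume that $E$ is modular, attached to a Hilbert newform $f$ of parallel weight two, and denote by $\Pi$ the corresponding automorphic representation. Put $L(\Ad,s)=L(\Sym^2E,s+1)$.

Let $p$ be a prime. We put $\rho=E[p]$ and denote by $\Ad$ the Galois module of trace zero endomorphisms of $T_pE$. Consider the assumptions:

\medskip
\noindent$(\star)$ $p\geq7$ is unramified in $F$, and $p-1>d$;

\smallskip
\noindent{\bf (Mult)} every prime above $p$ divides $\gn$, and $p\nmid\ord_v(j_E)$ for all $v\mid\gn$;

\smallskip
\noindent{\bf (Irr)} $\rho$ is irreducible.

\medskip
Fix any isomorphism $\iota:\C\cong\ov\Q_p$. Throughout, $|\cdot|$ is the resulting $p$-adic absolute value on $\C$, with valuation ring $\cO$ and maximal ideal $\gp$. We write $x\sim y$ if $|x|=|y|$.

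Two kinds of periods are attached to $E$. Choose an invariant differential $\omega$ on $E$ which is a N\'eron differential at the primes above $p$, and put
\[
\Omega_\tau=i\int_{E_\tau(\C)}\omega\wedge\ov\omega\quad(\tau\in\Sigma),\qquad \Omega_E=\prod_{\tau\in\Sigma}\Omega_\tau .
\]
On the other hand, the form $\omega_f=(2\pi i)^df(z)\,dz$ has a class in the middle cohomology of the Hilbert modular variety for $\mathrm{PGL}_2$ of level $\Gamma_0(\gn)$. The $f$-eigenspace in the cohomology with coefficients in $\Z_{(p)}$, taken modulo torsion, is a sum of lines indexed by the signs $\epsilon\in\{\pm1\}^\Sigma$. The $\epsilon$-component of $\omega_f$ is $\Omega_f^\epsilon$ times a generator of the corresponding line.

\begin{theoA}
Assume $(\star)$, {\bf (Mult)} and {\bf (Irr)}. Then $\Omega_f^\epsilon\,\Omega_f^{-\epsilon}\sim\Omega_E$ for all $\epsilon$.
\end{theoA}

Over $\Q$ such a relation comes from the modular parametrization. For $d\geq2$ no correspondence between $E$ and the Hilbert modular variety is known in general, and this has been the obstacle to the Tamagawa number conjecture of Bloch and Kato \cite{BK} for the adjoint motive. Over $\Q$ the conjecture was treated by Diamond, Flach and Guo \cite{DFG}, following Wiles \cite{Wi}. Over $F$, Dimitrov \cite[Theorem B]{Di2} proved a formula for $L(\Ad,1)/\Omega_f^\epsilon\Omega_f^{-\epsilon}$ at primes not dividing the level, and pointed out that the comparison of these periods with the motivic ones is an open problem. We solve it at the primes considered here.

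\begin{theoB}
Assume $(\star)$, {\bf (Mult)} and {\bf (Irr)}. Then $\rH^1_\rf(F,\Ad\otimes\Q_p/\Z_p)$ is finite and
\[
\frac{\N(\gn)\,L(\Sym^2E,2)}{\pi^d\,\Omega_E}\ \sim\ \#\rH^1_\rf(F,\Ad\otimes\Q_p/\Z_p).
\]
This is the $p$-part of the Tamagawa number formula for the motive $\Sym^2h^1(E)(2)$.
\end{theoB}

As $\iota$ is arbitrary, the left hand side is algebraic and has the predicted valuation at every prime above $p$. The number $\Omega_E$ is also the period in the Birch and Swinnerton-Dyer conjecture for $E$ over a CM quadratic extension of $F$, and we obtain a Gross--Zagier formula free of automorphic periods.

\begin{corC}
Keep the same assumptions. Let $K'/F$ be a totally imaginary quadratic extension, unramified at $\gn$, over which $E$ has root number $-1$. Let $P\in E(K')\otimes\Q$ be the Heegner point given by a Shimura curve parametrization which is surjective on $\rH_1(\,\cdot\,,\F_p)$. Then
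\[
L'(E/K',1)=u\cdot \mathrm{disc}(K')^{-1/2}\,\Omega_E\,\langle P,P\rangle_{K'}\quad\text{with }u\in\cO^\times .
\]
\end{corC}

\begin{rque}
Relations between the periods of $f$ and of $E$ were conjectured by Oda \cite{Od} and Shimura. Up to algebraic factors, Petersson norms were factored by Harris \cite{Ha} and Yoshida \cite{Yo}. Following Prasanna's work over $\Q$ \cite{Pr}, Ichino and Prasanna \cite{IP} conjectured an integral factorization at primes not dividing the level. They also proposed to deduce it from the non-vanishing modulo $p$ of a quaternionic theta lift. We follow that proposal and rely on their inner product formula. See \cite{KP} for recent bounds on the Selmer group. To our knowledge, Theorem B gives the first cases of the conjecture over $F\neq\Q$, with motivic periods and at a specified prime, for curves which neither have complex multiplication nor come from $\Q$.
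\end{rque}

\begin{rque}
Examples abound for every pair $(F,p)$ satisfying $(\star)$. The curve $y^2+xy=x^3+a$ is semistable of discriminant $-a(1+432a)$. It satisfies {\bf (Mult)} if this discriminant is squarefree and $p\mid a$. For $a$ outside a thin set it satisfies {\bf (Irr)} and is modular \cite{FLS}.
\end{rque}

\begin{rque}
We do not reach the primes of good reduction. The assumption {\bf (Mult)} is used in an essential way in \S\ref{nonvan}. Nor do we identify the individual periods $\Omega_f^\epsilon$.
\end{rque}

\subsection{General strategy of the proof.}

By the Taylor--Wiles method, the order of the Selmer group is the congruence number $\eta$ of $f$. On a Shimura curve, where $E$ is a quotient of the Jacobian, the Petersson norm of $f$ is $\eta\,\Omega_\tau$. The problem is to pass from the $d$ Shimura curves to $L(\Ad,1)$.

A partition $\Sigma=I_1\sqcup I_2\sqcup I_3$ gives three quaternion algebras $B_i$, split at $I_i$, with trivial product in the Brauer group. The product of their Shimura varieties maps to a Siegel variety and so carries a theta function. By the Rallis formula, the norm of its $f$-component is $L(\Ad,1)$. If this component is non-zero modulo $p$, then $L(\Ad,1)$ is a product of three integrally normalized Petersson norms. Varying the partition, one is reduced to curves.

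To prove the non-vanishing, we evaluate at points with complex multiplication by $K=F(\sqrt{-p})$. Since $K/F$ is ramified above $p$, all CM types become equal modulo $p$, and the points attached to different partitions have the same reduction in the Siegel variety (Proposition \ref{cong}). This is reminiscent of the Jochnowitz congruences \cite{BD}, but here it is the archimedean signature that changes. It then suffices to treat the partition $(\Sigma,\varnothing,\varnothing)$, where $q$-expansions are available. There the assertion is that a Hilbert eigenform of weight $p+1$ does not vanish on the superspecial locus, which we prove by a variant of Mazur's principle. The CM periods are finally eliminated by averaging over all CM types, a device borrowed from Yuan and Zhang \cite{YZ}.

\medskip
The three assumptions are in force from now on. We write $q_v$ for the norm of a prime $v$, $\A$ for the ad\`eles of $F$, and $\Ap$ for the finite ad\`eles prime to $p$. For a quaternion algebra $B$ we write $\nu$ for the reduced norm, $B^1$ for its kernel, and $[B^1]=B^1(F)\backslash B^1(\A)$.

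\section{Congruence numbers.}

\subsection{Freeness results.}

By {\bf (Mult)} the image of $\rho$ contains a transvection. By {\bf (Irr)} it therefore contains $\SL_2(\F_p)$, and this remains true over any abelian extension of $F$.

\begin{lemma}\label{tres}
Let $v\mid p$. No twist of $\rho$ becomes finite flat over a tamely ramified extension $L$ of $F_v$.
\end{lemma}

\begin{proof}
After enlarging $L$, the representation cuts out $L(q_E^{1/p})$, where $\mu_p\subset L$ and the Tate parameter $q_E$ has valuation prime to $p$. This extension violates the ramification bound of \cite{Fo}.
\end{proof}

Let $\T$ be the Hecke algebra over $\Z_p$ of cusp forms of parallel weight two, level $\Gamma_0(\gn)$ and trivial character, localized at the maximal ideal $\gm$ attached to $\rho$. All its eigenforms are new, by {\bf (Mult)} and Lemma \ref{tres}. Let $\eta$ be the power of $p$ generating the congruence ideal of $f:\T\to\Z_p$. For a quaternion algebra $B$ of discriminant dividing $\gn$, let $X_B$ be the Shimura variety of $B^\times/F^\times$ whose level is an Eichler order of reduced discriminant $\gn$. Its stabilizers have order prime to $p$, since $[F(\mu_p):F]>2$.

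\begin{prop}\label{RT}
Let $B$ be split at $r$ real places, with either $r\leq1$ or $B=M_2(F)$. Then $\rH^r(X_B,\Z_p)_\gm$ is free of rank $2^r$ over $\T$. Moreover $\#\rH^1_\rf(F,\Ad\otimes\Q_p/\Z_p)=\eta$.
\end{prop}

\begin{proof}
This is the minimal case of the Taylor--Wiles method, and we only check the local conditions. Let $\chi$ be the cyclotomic character. For $v\mid\gn$, $T_pE$ is locally an extension of an unramified character $\mu_v$ by $\chi\mu_v$. Consider the deformations of $\rho$ of determinant $\chi$, unramified outside $\gn$, which have this form at all $v\mid\gn$. Since $\rho$ is non-split at $v$, a local lifting to a ring $A$ amounts to a line and a cocycle with values in $A(1)$. By Kummer theory these are unobstructed. Hence the local lifting ring is formally smooth, of relative dimension $3+[F_v:\Q_p]$ if $v\mid p$ and $3$ otherwise.

At every level the localized cohomology is torsion free and concentrated in degree $r$. For $B=M_2(F)$ this is \cite[Theorem 7.1.1]{CT}. The patching argument \cite{Dia,Fu,Ki} thus takes place over a regular ring. It shows that the cohomology is free over $\T$, and that $\T$ is the universal deformation ring and a complete intersection. So $\eta$ is the order of the Selmer group of the deformation problem \cite{Wi}.

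The local condition at $v\mid\gn$ is the image of $\rH^1(F_v,\Q_p/\Z_p(1))$, hence the image of $\rH^1(F_v,\Q_p(1))$. The kernel of $\rH^1(F_v,\Q_p(1))\to\rH^1(F_v,\Ad\otimes\Q_p)$ is spanned by $q_E$, so its image is that of the units. This image is contained in $\rH^1_\rf$ and has the same dimension. The Selmer group is therefore that of Bloch and Kato.
\end{proof}

Together with Poincar\'e duality, freeness has the following standard consequences.

\begin{enumerate}
\item[(F1)] If $B$ is totally definite and $\phi:X_B\to\Z$ is a primitive $f$-eigenfunction, then its Petersson norm is $\sim\eta$.
\item[(F2)] If $B$ is split at one real place $\tau$, then by Faltings' isogeny theorem $E$ is a quotient of the Jacobian of $X_B$. By {\bf (Irr)} we can choose the quotient map to be surjective on $p$-adic Tate modules, and then its degree is $\sim\eta$. The pull-back $\omega_B$ of $\omega$ satisfies $\int_{X_B(\C)}\omega_B\wedge\ov\omega_B\sim\eta\,\Omega_\tau$.
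\item[(F3)] For $B=M_2(F)$ we have $\int\omega_f\wedge\ov\omega_f\sim\eta\,\Omega_f^\epsilon\Omega_f^{-\epsilon}$.
\end{enumerate}

In (F1), $\phi$ takes a unit value on every coset $B^1(\Ap)\gamma$. Indeed, by weak approximation such a coset covers a fibre of the map induced by $\nu$ from $X_B$ to the narrow class group modulo squares. The restriction of $\phi$ to this fibre is a combination, with unit coefficients, of quadratic twists of $\phi$. These twists are linearly independent modulo $p$, because $\rho$ is not dihedral.

\subsection{A Hecke projector.}

For $v\nmid\gn$ let $H_v$ be the Hecke operator of $\SL_2(F_v)$ attached to $\mathrm{diag}(\varpi_v,\varpi_v^{-1})$, where $\varpi_v$ is a uniformizer. Its eigenvalue on $f$ is $a_v(f)^2-q_v-1$. By \cite[Theorem 4.1.2]{Ra}, the eigenvalues of the $H_v$ determine a cuspidal representation of $\GL_2$ up to twist.

Call a cuspidal representation of parallel weight two \emph{admissible} if, up to a local twist, it is unramified at each $v\nmid\gn$, has an Iwahori fixed vector at each $v\mid\gn$ prime to $p$, and has depth zero at each $v\mid p$. These representations give finitely many systems of eigenvalues for the $H_v$.

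\begin{lemma}\label{proj}
There exists $t\in\Z_{(p)}[H_v: v\nmid\gn]$ which acts on $f$ by $\eta$, and which kills the constant functions and every admissible representation that is not a twist of $\Pi$.
\end{lemma}

\begin{proof}
Suppose that the eigenvalues of an admissible $\Pi'$ are congruent to those of $\Pi$. Its residual representation is then a twist of $\rho$. As $p$ is odd, we can twist $\Pi'$ so that its residual representation is $\rho$ and its central character is trivial. Then $\Pi'$ is unramified outside $\gn$. At each $v\mid\gn$ it is an unramified twist of the Steinberg representation, where for $v\mid p$ we use Lemma \ref{tres} and local-global compatibility \cite{Sk}. Thus $\Pi'$ contributes to $\T$.

It follows that the relevant local component of the algebra generated by the $H_v$ is the subalgebra of $\T$ generated by the $T_v^2$. We must show that it equals $\T$. By Chebotarev's theorem and Hensel's lemma it contains every trace of the universal deformation which is a unit. The other traces are obtained from $\tr(g)\tr(h)=\tr(gh)+\det(h)\tr(gh^{-1})$, by choosing $h$ so that $\tr(h)$ and $\tr(gh)$ are units.
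\end{proof}

\section{Theta constants and complex multiplication.}

\subsection{Theta constants.}\label{thetac}

Let $W$ be a symplectic $\Q$-vector space of dimension $2g$, with a self-dual lattice $L\subset W\otimes\Q_p$ and a positive complex structure. These data define a polarized abelian variety $\cA$ up to prime-to-$p$ isogeny, with a full prime-to-$p$ level structure.

Let $\cS(W)$ be the Weil representation over the finite ad\`eles prime to $p$, and $\cS(W,\cO)$ the submodule of $\cO$-valued Schwartz functions. This submodule is independent of the Schr\"odinger model and stable under the metaplectic group. Let $\varphi_p$ be a unit vector fixed by $L$ in the Heisenberg representation at $p$, and $\varphi_\infty$ a unit vacuum vector at infinity. Applying the theta distribution to $\varphi\otimes\varphi_p\otimes\varphi_\infty$ gives a linear form $\Theta:\cS(W)\to\C$.

\begin{lemma}\label{key}
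Suppose that $\cA$ is defined over $\ov\Q$ and has good reduction above $p$. Let $\alpha$ generate its invariant $g$-forms at all primes above $p$. There is $\vartheta\in\C^\times$, independent of $\iota$, such that:
\begin{enumerate}
\item $(\vartheta\ov\vartheta)^2\sim\pi^{-2g}\int_{\cA(\C)}\alpha\wedge\ov\alpha$;
\item $\vartheta^{-1}\Theta$ maps $\cS(W,\cO)$ onto $\cO$;
\item up to a scalar, the reduction of $\vartheta^{-1}\Theta$ modulo $\gp$ depends only on the reduction $\ov\cA$ of $\cA$, with its polarization and level structure.
\end{enumerate}
\end{lemma}

\begin{proof}
In a symplectic basis adapted to $L$, with period matrix $Z$, we have
\[
\Theta(\varphi)=\zeta\det(2\,\mathrm{Im}Z)^{1/4}\,\theta_\varphi(Z),\qquad\theta_\varphi(Z)=\sum_{x\in\Z_{(p)}^g}\varphi(x)e^{\pi i\,{}^txZx},\qquad\zeta\ov\zeta=1 .
\]
The products $\theta_\varphi\theta_{\varphi'}$ are Siegel modular forms of weight one and level prime to $p$, with integral $q$-expansions. Hence they are sections of the Hodge line bundle on the Siegel scheme over $\cO$ \cite[Chapter V]{FC}. They have no common zero, because the square of an ample line bundle on an abelian variety has no base point \cite{Mu}. Write $\alpha=\alpha_0(2\pi i)^gdz_1\cdots dz_g$. Then $\vartheta=\zeta\det(2\,\mathrm{Im}Z)^{1/4}\alpha_0^{1/2}$ has the required properties.
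\end{proof}

\subsection{Reduction of CM abelian varieties.}\label{cm}

Put $K=F(\varpi)$ with $\varpi^2=-p$. For a CM type $\Psi$ of $K$ and $I\subset\Sigma$, let $\Psi^I$ be the type which differs from $\Psi$ exactly above $I$. Let $A_\Psi$ be an abelian variety of type $(\cO_K,\Psi)$ with a compatible polarization of degree prime to $p$. It is unique up to prime-to-$p$ isogeny, and the polarization is unique up to a totally positive $p$-unit of $F$.

Let $\alpha_\tau$ be a differential on $A_\Psi$ on which $F$ acts through $\tau$, and which is primitive at all primes above $p$. Using the pairing on Betti cohomology given by the polarization, put
\begin{equation}\label{aM}
a(\Psi,\tau)=|\pi^{-2}\langle\alpha_\tau,\ov\alpha_\tau\rangle|,\qquad M(\Psi)=\prod_{\tau\in\Sigma}a(\Psi,\tau)^{1/2}.
\end{equation}
These positive real numbers do not depend on the choices.

Since $p$ is unramified in $F$, the Lie algebra of the reduction $\ov A_\Psi$ is a sum of lines stable under $\cO_K$, so it is killed by $\varpi$. Comparing degrees, we see that $\ov A_\Psi[\varpi]$ is the kernel of Frobenius. In particular $\ov A_\Psi$ is superspecial. Hence $\Hom^0_K(\ov A_\Psi,\ov A_{\Psi'})$ is a positive definite hermitian line over $K$. On the Dieudonn\'e modules Frobenius has the same image as $\varpi$. It follows that an element of this line whose norm is a $p$-unit is a prime-to-$p$ quasi-isogeny.

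For $\tau\in\Sigma$ let $v(\tau)$ be the prime of $F$ defined by $\iota\circ\tau$. Choose a $p$-unit $u_\tau\in F^\times$ which fails to be a local norm from $K$ exactly at $\tau$ and $v(\tau)$. Put $u_I=\prod_{\tau\in I}u_\tau$.

\begin{lemma}\label{herm}
If $\Psi'=\Psi^I$, the discriminants of the hermitian lines $\Hom^0_K(\ov A_\Psi,\ov A_{\Psi'})$ and $\Hom_K(\rH_1(A_\Psi,\Q),\rH_1(A_{\Psi'},\Q))$ differ by $u_I$ modulo norms.
\end{lemma}

\begin{proof}
Both discriminants are multiplicative under composition, so we may assume that $I=\{\tau\}$. The two lines agree at the finite places prime to $p$, and among the real places they differ only at $\tau$. If $v\mid p$ and $v\neq v(\tau)$, the $v$-divisible groups of $A_\Psi$ and $A_{\Psi'}$ over $\cO$ have the same type and are isomorphic. Their homomorphisms identify the two lines at $v$. The product formula gives the result at $v(\tau)$.
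\end{proof}

\section{Triples of quaternion algebras.}

\subsection{The symplectic space attached to a partition.}\label{triple}

Fix a CM type $\Phi$. Choose $\delta\in K$ with $\ov\delta=-\delta$, such that $\delta\varpi$ is a $p$-unit and $\tr_{K/\Q}(\delta x\ov y)$ is a Riemann form of type $\Phi$. For $\lambda\in F^\times$ let $(K,\lambda)$ be the quaternion algebra $K\oplus Kj$ with $j^2=\lambda$. Choose a totally positive $p$-unit $c$ such that $D=(K,-c)$ is split at all finite places prime to $p$. This is possible because $D$ is allowed to ramify above $p$.

To an ordered partition $\Sigma=I_1\sqcup I_2\sqcup I_3$ we attach
\[
\lambda_1=u_{I_1}u_\Sigma^{-1},\qquad\lambda_2=-c\,u_{I_2},\qquad\lambda_3=-c^{-1}u_{I_3},\qquad B_i=(K,\lambda_i)=K\oplus Kj_i .
\]
Then $\lambda_1\lambda_2\lambda_3=1$, and $B_i$ depends only on the pair $(i,I_i)$. It is split at all finite places prime to $p$, and $I_i$ is its set of split real places. The order $R_{i,p}=(\cO_K\oplus\cO_Kj_i)\otimes\Z_p$ has reduced discriminant $p$.

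Let the three copies of $K$ act on a line $Ke_0$ by multiplication, and let $j_1j_2j_3$ act by conjugation. Inducing to $B_1\otimes_FB_2\otimes_FB_3$ gives a module
\[
W=Ke_0\oplus Ke_1\oplus Ke_2\oplus Ke_3,\qquad xe_i:=j_i(xe_0).
\]
We make the sum orthogonal and put
\[
\langle xe_0,ye_0\rangle=\tr_{K/\Q}(\delta x\ov y),\qquad\langle xe_i,ye_i\rangle=\tr_{K/\Q}(-\lambda_i\delta x\ov y).
\]
The adjoint of $b\in B_i$ is its conjugate, so $G=B_1^1\times B_2^1\times B_3^1$ maps to $\mathrm{Sp}(W)$. The lattice $L=\bigoplus_a(\cO_K\otimes\Z_p)e_a$ is self-dual and stable under the three orders $R_{i,p}$. At $\tau\in I_i$ we take the complex structure given by $K_\tau\subset B_{i,\tau}$ and $\Phi$. It is positive, and the resulting abelian variety is
\[
\cA=A_\Phi\times A_{\Phi^{I_1}}\times A_{\Phi^{I_2}}\times A_{\Phi^{I_3}} .
\]
By Lemma \ref{key}(1),
\begin{equation}\label{vartheta}
|\vartheta\ov\vartheta|=M(\Phi)\prod_{i=1}^3M(\Phi^{I_i}).
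\end{equation}

The metaplectic cover splits over $G(\A)$, compatibly with its splitting over rational points (see \cite{IP}). Over $G(\Ap)$ the splitting is unique, as the groups $\SL_2(F_v)$ are perfect. We write $g\varphi$ for the resulting action.

\subsection{The congruence.}

\begin{prop}\label{cong}
Let $(W,\cA,B_i)$ and $(W',\cA',B_i')$ be attached to two partitions. There is a prime-to-$p$ quasi-isogeny $\ov\cA\to\ov\cA'$ preserving the polarizations, such that the induced isometry $W\otimes_F\Ap\cong W'\otimes_F\Ap$ carries $B_i\otimes\Ap$ onto $B_i'\otimes\Ap$ for $i=1,2,3$.
\end{prop}

\begin{proof}
We first show that there is a quaternion algebra $D_i\subset\End^0(\ov\cA)$ with $D_i\otimes\Ap=B_i\otimes\Ap$. If $I_i$ is empty we take $D_i=B_i$. Otherwise $\cA$ is a point of the Shimura variety of Hodge type whose group $G_i$ is generated by $B_i^1$ and by the torus of those $(z_1,z_2,z_3)\in(K^\times)^3$ which are rational similitudes of $W$. We use Tate's theorem with tensors \cite[Theorem 6.4.1]{KMS}. It states that the $\Q$-group of self quasi-isogenies of $\ov\cA$ preserving the tensors of $G_i$ becomes, over $\Q_\ell$ for each $\ell\ne p$, the centralizer in $G_i$ of a sufficiently divisible power of Frobenius. As $\ov\cA$ is supersingular, this centralizer is $G_i$. We let $D_i$ be the linear span of the derived group. The adelic equality follows from the $\ell$-adic ones, since $\End(\ov\cA)\otimes\Z_\ell=\End(T_\ell\ov\cA)$.

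The algebra $D_i$ contains the $i$-th copy of $K$, and the Rosati involution induces its canonical involution. Write $D_i=K\oplus Kk_i$, where $k_i$ induces conjugation on $K$. On Tate modules $k_i$ is a multiple of $j_i$ by an element of $K\otimes\Ap$. Hence it restricts to a $K$-linear quasi-isogeny $\ov A_\Phi\to\ov A_{\Phi^{I_i}}$ of norm $-k_i^2$. In the same way $j_i$ generates the Betti line of Lemma \ref{herm}, and has norm $-\lambda_i$. That lemma gives $k_i^2\equiv\lambda_iu_{I_i}$ modulo norms. After multiplying by elements of $K^\times$ we may therefore assume that $k_2^2=k_3^2=-c$.

The conjugate linear elements of $\End^0(\ov A_\Phi)$ form a line over $K$. Fix a generator $k_0$ whose square is a $p$-unit, independently of the partition. Normalize $k_1$ so that $k_1k_2k_3$ acts on $\ov A_\Phi$ by $k_0$. Then $k_1^2=c^{-2}k_0^2$. By \S\ref{cm}, each $k_i:\ov A_\Phi\to\ov A_{\Phi^{I_i}}$ is a prime-to-$p$ quasi-isogeny.

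Do the same for the second partition. Take the identity on $\ov A_\Phi$ and the maps $k_i'k_i^{-1}$ on the other three factors. This preserves the polarizations, because $k_i^2=k_i'^2$. It intertwines $D_i$ and $D_i'$, because both actions are induced from the same action of $K\otimes K\otimes K$ and $k_0$ on $\ov A_\Phi$.
\end{proof}

\subsection{Test vectors.}\label{test}

Let $v\nmid p$ be a prime. We can identify each $B_{i,v}$ with $M_2(F_v)$, and $W_v$ with $F_v^2\otimes M_2(F_v)$, in such a way that the Weil representation is the usual one on Schwartz functions on $M_2(F_v)$, for an unramified additive character. Here $B_1$ acts on $F_v^2$, while $B_2$ and $B_3$ act by left and right multiplication. Let $\varphi_v$ be the characteristic function of the standard Eichler order of level $\gn$. For almost all $v$ we take the identifications given by the lattice $\bigoplus\cO_Ke_a$.

We call any resulting $\varphi=\bigotimes\varphi_v\in\cS(W,\cO)$ a \emph{test vector}. It determines an Eichler order of reduced discriminant $\gn$ in each $B_i$, equal to $R_{i,p}$ at $p$. Conjugating the identifications by $(\gamma_i)\in\prod B_i^\times(\Ap)$ with $\prod\nu(\gamma_i)=1$ gives another test vector.

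By Eichler's commutation relation, $H_v$ has the same effect on $\varphi$ through each of the three factors of $G$. Thus $t\varphi\in\cS(W,\cO)$ is unambiguously defined.

\section{Non-vanishing modulo $p$.}\label{nonvan}

The aim of this section is to prove the following theorem.

\begin{theo}\label{unit}
For every partition and every test vector $\varphi$, we have
\[
\max_{g\in G(\Ap)}|\Theta(g\,t\varphi)|=|\vartheta| .
\]
\end{theo}

\subsection{Forms of weight $p+1$.}

Let $\ov Y$ be a connected component over $\ov\F_p$ of a Hilbert modular variety of sufficiently small level prime to $p$, and let $\underline\omega$ be its Hodge line bundle.

\begin{prop}\label{super}
Let $h$ be a non-zero cuspidal section of $\underline\omega^{p+1}$ on $\ov Y$, on which almost all $H_v$ act as they do on $f$. Then $h$ does not vanish identically on the superspecial locus.
\end{prop}

\begin{proof}
Extend $h$ by zero to the other components. The Hasse invariant is a section of $\underline\omega^{p-1}$ whose divisor $\sum_\tau Z_\tau$ is proper and has simple normal crossings \cite{GO}. Put $Z_T=\bigcap_{\tau\in T}Z_\tau$, so that $Z_\Sigma$ is the superspecial locus. By the Kodaira--Spencer isomorphism, $h$ is a $d$-form with logarithmic poles along $\sum Z_\tau$.

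Choose $T$ maximal such that $h|_{Z_T}\neq0$, and suppose that $T\neq\Sigma$. By maximality, the residue of $h$ is a non-zero \emph{regular} form of top degree on $Z_T$, with the same eigenvalues. Pick $\tau\notin T$ and put $v=v(\tau)$.

By Tian and Xiao \cite[Theorem 5.2]{TX}, $Z_T$ is a $(\mathbb P^1)^N$-bundle over the special fibre of a quaternionic Shimura variety $X$ with good reduction, compatibly with the Hecke operators prime to $p$. Since $\tau\notin T$, the quaternion algebra is split at $v$ and the level there is hyperspecial. The existence of a regular top form forces $N=0$.

The eigenvalues of $h$ thus occur in the Hodge cohomology of $X$ modulo $p$. As $\dim X\leq p-2$, they occur in de Rham cohomology \cite{DI}, and then in $\rH^\bullet_c(X(\C),\ov\F_p)$ by the comparison theorem of \cite{Fa}. Here $X$ is proper unless $T=\varnothing$. In that case one uses the cuspidality of $h$ and logarithmic cohomology with compact support on a toroidal compactification, as in \cite{Di1}.

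The Galois representation of a corresponding maximal ideal has the same adjoint as $\rho$. It is therefore a twist of $\rho$, and its image is not solvable. By \cite[Theorems 7.1.1 and 7.5.2]{CT}, the localized cohomology is concentrated in the middle degree and torsion free. So this twist of $\rho$ comes from a Hilbert eigenform of parallel weight two and level prime to $v$. It is then finite flat at $v$, contrary to Lemma \ref{tres}.
\end{proof}

\subsection{Proof of Theorem \ref{unit}.}

The inequality $\leq$ is Lemma \ref{key}(2). The isometry of Proposition \ref{cong} matches the groups $G(\Ap)$, the test vectors and the operators $t$ of two partitions. By Lemma \ref{key}(3) it therefore suffices to treat the partition $(\Sigma,\varnothing,\varnothing)$.

In that case $B_1=\End_F(K)$ and $B_2\cong B_3\cong D=K\oplus Kj$. We may identify $W$ with $K\otimes_FD$ in such a way that
\begin{equation}\label{lattice}
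L=\cO_K\otimes\langle1,j\rangle\ \oplus\ \varpi^{-1}\cO_K\otimes\langle\varpi,\varpi j\rangle ,
\end{equation}
the spans being over $\cO_F\otimes\Z_p$. Indeed, $\cO_K\otimes1+\varpi^{-1}\cO_K\otimes\varpi$ is the maximal order of $K\otimes_FK$ at $p$.

Let the complex structure on $K$ vary in $\gH^\Sigma$, where $\gH$ is the upper half plane. The lattices $\cO_K\subset\varpi^{-1}\cO_K$ give an isogeny $A\to A'$ of Hilbert--Blumenthal abelian varieties. By \eqref{lattice}, the abelian variety attached to $W$ is $A^2\times A'^2$. For $g_2,g_3\in D^1(\Ap)$, the theta constant of $(1,g_2,g_3)\varphi$ restricts to a Hilbert modular form of weight two. At a cusp where the kernel of $A\to A'$ is multiplicative, its $q$-expansion is $\sum_{x\in\Lambda}q^{\nu(x)}$. Here $\Lambda$ is the translate by $(g_2,g_3)$ of a locally principal ideal for Eichler orders of $D$ of reduced discriminant $\gn$.

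Let $\theta$ be the form obtained in the same way from $t\varphi$. Applying $t$ in the variable $g_3$, we see that $\theta$ is cuspidal and has the same $H_v$-eigenvalues as $f$. The coefficients of the series above are entries of Brandt matrices. Hence, if $\xi\,\nu(\Lambda)^{-1}$ is a prime $w\nmid\gn$, the coefficient of $q^\xi$ in $\theta$ is a unit times
\[
a_w(f)\,\phi(x_2)\,\phi(x_3)\ \eta/\langle\phi,\phi\rangle .
\]
Here $\phi$ is as in (F1), and $x_2,x_3\in X_D$ are the points determined by $g_2,g_3$. The last factor is a unit. We can choose $g_2,g_3$ so that $\phi(x_2)$ and $\phi(x_3)$ are units. By Chebotarev's theorem we can choose $w$, in the required narrow ideal class, so that $a_w(f)$ is a unit. Thus $\theta\not\equiv0$ modulo $\gp$.

Now consider the morphism $A\mapsto A^2\times(A^{(p)})^2$ from $\ov Y$ to the Siegel scheme, with level structures transported by Frobenius. The square of our theta constant pulls back to a section of $\underline\omega^{2p+2}$ with $q$-expansion $\theta^2$. This section equals $h^2$, where $h$ is the product of the Hasse invariant with the reduction of $\theta$ on the ordinary locus. As $\ov Y$ is normal, $h$ is regular everywhere. By Proposition \ref{super}, it is non-zero at some superspecial point.

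Our CM point corresponds to the isogeny $A_\Phi\to A_\Phi/A_\Phi[\varpi]$, which reduces to Frobenius by \S\ref{cm}. So $\ov\cA$ is the image of the superspecial point $\ov A_\Phi$. The superspecial locus is the Shimura set of a definite quaternion algebra \cite{TX}. By weak approximation, $\SL_2(\Ap)$ acts transitively on the superspecial points in the prime-to-$p$ tower over $\ov Y$. Hence $h$ is non-zero at the translate of $\ov A_\Phi$ by some $g_1\in B_1^1(\Ap)$. This says that $\vartheta^{-1}\Theta((g_1,g_2,g_3)t\varphi)$ is a unit. \qed

\section{Petersson norms.}

\subsection{The inner product formula.}\label{rallis}

In this paragraph no $I_i$ is equal to $\Sigma$, so the $B_i$ are division algebras. We normalize the Haar measure on $B_i^1(\A)$ as follows. The norm one groups of the local Eichler orders have volume one, as do the compact real groups. At a split real place, the discrete series of weight two has formal degree one, which amounts to dividing the hyperbolic area by $4\pi$. Eichler's mass formula then reads
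\begin{equation}\label{mass}
\mathrm{vol}[B_i^1]\sim\pi^{-2d}\zeta_F(2)\prod_{v\mid\gn,\ v\nmid p}(q_v+1).
\end{equation}

Let $f_i$ be a new vector in the Jacquet--Langlands transfer of $\Pi$ to $B_i^\times$, holomorphic for the complex structure of \S\ref{triple}. We choose it depending only on $(i,I_i)$. The new vector for the Eichler order given by a test vector is $f_i(\,\cdot\,\gamma_i)$, for some $\gamma_i\in B_i^\times(\Ap)$. Put
\[
(f_i,f_i)=\int_{[B_i^1]}f_i(g\gamma_i)\ov{f_i(g\gamma_i)}\,dg,\qquad
S(f_i)=\sup_g|f_i(g\gamma_i)|\cdot\sup_g|\ov{f_i(g\gamma_i)}|,
\]
where the suprema are over $g\in B_i^1(\Ap)$. Since $\Pi$ is not dihedral, $f_i\ov f_i$ is orthogonal to every non-trivial character of the reduced norm. So $(f_i,f_i)$ is independent of $\gamma_i$, and agrees with the corresponding integral over $X_{B_i}$ up to a power of $2$. Define
\[
N_i(I_i)=\frac{|(f_i,f_i)|\,M(\Phi^{I_i})}{S(f_i)},\qquad\cL=\pi^{-4d}p^{2d}L(\Ad,1).
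\]
The number $N_i(I_i)$ does not change when $f_i$ is multiplied by a scalar.

\begin{prop}\label{three}
The numbers $S(f_i)$ are finite, non-zero and independent of the $\gamma_i$. Moreover
\[
N_1(I_1)\,N_2(I_2)\,N_3(I_3)=|\eta^2\cL|\,M(\Phi)^{-1}.
\]
\end{prop}

\begin{proof}
Consider the theta function of $t\varphi\otimes\varphi_p\otimes\varphi_\infty$ on $G(\A)$. In each variable it is a holomorphic form of parallel weight two. The group $R_{i,p}^1$ acts on $\varphi_p$ by a character, which is tame because the abelianization of this group has order prime to $p$. Automorphic representations of $B_i^1$ extend to $B_i^\times$ \cite{HS}, and the infinite dimensional ones that can occur here are admissible. By Lemma \ref{proj}, only $\Pi$ remains after applying $t$. In $\Pi$ the only vector with the required transformation properties is the new vector. Hence the theta function equals
\[
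C\,f_1(g_1\gamma_1)f_2(g_2\gamma_2)f_3(g_3\gamma_3)
\]
for some $C\in\C$. Theorem \ref{unit} shows that $C\ne0$, so the characters above are trivial.

The primes $v(\tau)$, and hence all our constructions, are unchanged if $\iota$ is composed with complex conjugation. Applying Theorem \ref{unit} to both isomorphisms, we get
\begin{equation}\label{sup}
|C\ov C|\prod_iS(f_i)=|\vartheta\ov\vartheta| .
\end{equation}

We next use the Rallis inner product formula for this dual pair \cite[Chapter 4]{IP}. Let $\theta_1(g_2,g_3)$ be the integral over $[B_1^1]$ of the theta function of $\varphi\otimes\varphi_p\otimes\varphi_\infty$ against $\ov{f_1(\,\cdot\,\gamma_1)}$. The formula states that, up to a power of $2$, the mean value of $\theta_1\ov\theta_1$ is
\[
\langle\varphi,\varphi\rangle\,(f_1,f_1)\,\frac{L^{\gn}(\Ad,1)}{\zeta_F^{\gn}(2)^2}\prod_{v\mid\gn\infty}Z_v,\qquad
Z_v=\int_{B_{1,v}^1}\frac{\langle g\varphi_v,\varphi_v\rangle}{\langle\varphi_v,\varphi_v\rangle}\,\ov{\sigma_v(g)}\,dg .
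\]
Here $\sigma_v$ is the normalized matrix coefficient of the new vector, and the superscript $\gn$ removes the Euler factors at $\gn$. In \cite{IP} the mean is taken over the similitude group. As $\Pi$ is not dihedral, it equals the mean over $[B_2^1]\times[B_3^1]$. The number $\langle\varphi,\varphi\rangle$ is a $p$-adic unit.

If $B_{1,v}^1$ is compact, then $Z_v=1$. At a split real place the vacuum generates the discrete series of weight two, so again $Z_v=1$.

Suppose that $v\mid\gn$ and that $B_{1,v}$ is split. In a Schr\"odinger model, $\varphi_v$ is proportional to the characteristic function of a lattice $\Lambda$ in a quadratic space of dimension four and square discriminant, with $v\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$ and $[\Lambda^\vee:\Lambda]=q_v^2$. For $v\nmid p$ this holds by definition. For $v\mid p$ the inclusions hold because $L$ is stable under the Eichler order $R_{1,p}$. The index is $q_v^2$ because the two eigenvalues of $j_1$ on $L/\varpi L$ have equal multiplicity.

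Let $e=1$ if the quadratic space is split, as it is for $v\nmid p$, and $e=-1$ otherwise. An element of length $\ell$ in the affine Weyl group has an Iwahori double coset of volume $q_v^\ell$. On it, the two matrix coefficients are $(e/q_v)^\ell$ and $(-1/q_v)^\ell$. Hence
\[
Z_v=1+2\sum_{\ell\geq1}(-e/q_v)^\ell=\frac{q_v-e}{q_v+e}.
\]

We have $\eta\,\theta_1=C\,(f_1,f_1)\,f_2f_3$. At $v\mid\gn$ the Euler factor of $L(\Ad,1)$ is $(1-q_v^{-2})^{-1}$. Using \eqref{mass} for $i=2,3$, we find
\begin{equation}\label{norm}
C\ov C\prod_i(f_i,f_i)\sim\eta^2\pi^{-4d}L(\Ad,1)\prod_{v\mid\gn,\ v\nmid p}\frac{(q_v+1)^2Z_v}{1-q_v^{-2}}\ \prod_{v\mid p}\frac{Z_v}{1-q_v^{-2}}\sim\eta^2\cL .
\end{equation}
Indeed, each factor in the two products is $q_v^2$ times a $p$-adic unit. The stated identity follows from \eqref{vartheta}, \eqref{sup} and \eqref{norm}.

Finally, $S(f_i)$ depends only on $\nu(\gamma_i)$, and we have just shown that $\prod_iS(f_i)$ is the same for all test vectors. Suppose that multiplying $\nu(\gamma_i)$ by an id\`ele $x$ multiplies $S(f_i)$ by $s_i$. Then $s_i$ depends only on $x$ modulo squares, since the central character is trivial. By \S\ref{test} we have $s_1s_2=s_1s_3=s_2s_3=1$, so $s_i=1$.
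\end{proof}

By (F1) and the remark following it,
\begin{equation}\label{empty}
N_i(\varnothing)=|\eta|\,M(\Phi)\qquad(i=1,2,3).
\end{equation}

\subsection{The case of a Shimura curve.}

\begin{prop}\label{curve}
For $\tau\in\Sigma$ we have
\[
N_3(\{\tau\})=\left|\frac{p\,\eta\,\Omega_\tau}{\pi^3}\right|\frac{M(\Phi^{\tau})}{a(\Phi,\tau)\,a(\Phi^\tau,\tau)} .
\]
\end{prop}

\begin{proof}
Put $B=B_3$ and $\gamma=\gamma_3$. The plane $Ke_0\oplus Ke_3$ is skew-hermitian over the first copy of $K$, and its special unitary group is $B^1$. It defines a family of polarized abelian varieties with $\cO_K$-action over the unit disc, with coordinate $w$, whose fibre at $w=0$ is $A_\Phi\times A_{\Phi^\tau}$. We scale $f_3$ so that $f_3(g\gamma)$ is the value of $\omega_B/dw$ at the point $[0,g\gamma]$. By (F2) we have $(f_3,f_3)\sim\eta\,\Omega_\tau/\pi$. It remains to show that
\begin{equation}\label{S}
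S(f_3)=|\pi^2/p|\ a(\Phi,\tau)\,a(\Phi^\tau,\tau).
\end{equation}

\emph{The Kodaira--Spencer map.} Consider the eigenspace for the embedding in $\Phi$ above $\tau$, inside the integral de Rham cohomology of $A_\Phi\times A_{\Phi^\tau}$. It has a basis $\alpha,\beta$ coming from the two factors, with $\alpha$ holomorphic and $\beta$ antiholomorphic. At the point $w$ the Hodge line is spanned by $\alpha+\kappa w\beta$, where $\kappa\ov\kappa=\pm\langle\alpha,\ov\alpha\rangle/\langle\beta,\ov\beta\rangle$.

Let $\alpha'$ be the differential $\alpha_\tau$ of $A_{\Phi^\tau}$. The integral de Rham cohomology of $A_{\Phi^\tau}$ is free of rank one over $\cO\otimes\cO_K$, and $\alpha',\beta$ generate the two eigenlines above $\tau$. Their de Rham pairing is therefore a unit times $\sqrt p$, and their Betti pairing is $2\pi i$ times this. As $\beta$ is proportional to $\ov{\alpha'}$, we get $\langle\alpha',\ov{\alpha'}\rangle\langle\beta,\ov\beta\rangle\sim\pi^2p$. So the right hand side of \eqref{S} is $|\kappa\ov\kappa|$. It is enough to prove that
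\begin{equation}\label{kappa}
\max_{g\in B^1(\Ap)}|f_3(g\gamma)|=|\kappa|,
\end{equation}
since the same argument applies to the conjugate of $\iota$.

\emph{The integral model.} Add a full level structure at a large auxiliary prime whose norm is not $0$ or $\pm1$ modulo $p$. The connected component $Y$ of our point in the resulting unitary Shimura curve covers a component of $X_B$, with degree prime to $p$. Let $\cY$ be its closure in the integral moduli scheme. It is proper, because the hermitian plane is definite at the other real places.

We recall its local model (see \cite[Chapter 3]{RZ} and \cite{Pa}). Only the $\tau$-component of the Hodge filtration moves. That component of de Rham cohomology has a basis $b_1,b_2,\varpi b_1,\varpi b_2$ with $b_1,b_2$ isotropic. Let $s\in\cO$ be the image of $\varpi$. In characteristic zero the possible filtrations are
\[
\big\langle(\varpi+s)(ub_1+b_2),\ (\varpi-s)(-ub_1+b_2)\big\rangle=\big\langle\varpi b_2+xb_1,\ \varpi b_1+yb_2\big\rangle,
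\]
where $u\in\mathbb P^1$, $x=su$ and $y=s/u$. Their closure is the conic $xy=-p$. Hence $\cY$ is semistable, and its nodes are the points where $\varpi$ kills the Lie algebra. The tube of a node is the annulus $|s|<|u|<|s|^{-1}$.

Each point $[0,g\gamma]$ reduces to a node. It satisfies $|u|=1$, because the two eigenlines of its Hodge filtration come from different factors. The Gauss--Manin connection has coefficients in the span of $dx$ and $dy$. Where $|u|=1$, these forms lie in $\gp\,du/u$. Therefore $du/u$ is a unit multiple of $\kappa\,dw$ at each of our points.

Conversely, every node $z$ is the reduction of some $[0,g\gamma]$. Indeed, on the abelian variety $A_z$ the kernel of $\varpi$ is the kernel of Frobenius. So $A_z$ is determined, up to prime-to-$p$ isogeny, by the definite hermitian plane $\Hom_K^0(\ov A_\Phi,A_z)$ and a unimodular lattice in it at $p$. The isometry class of this plane is independent of $z$ away from $p$. It is also independent of $z$ at the primes $v\mid p$ other than $v(\tau)$, where the $v$-divisible group lifts uniquely and the plane is read off from the Tate module. By the product formula the same holds at $v(\tau)$. Unimodular lattices in a given local plane are isometric. Hence any two nodes differ by a prime-to-$p$ Hecke translation in the unitary group. As they lie on the same component $Y$, we can adjust this translation by an automorphism of $A_\Phi$ up to prime-to-$p$ isogeny, so that it lies in $B^1(\Ap)$.

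\emph{The residues.} Over $\ov\Q_p$ we have $E_\tau=\mathbb G_m/q_E^{\Z}$, and $\omega$ is a unit multiple of the canonical differential. On the annulus of a node $z$, the map $Y\to E_\tau$ lifts to an invertible function. This function is a constant times $u^{n_z}(1+h)$, with $n_z\in\Z$ and $|h|<1$. On the circle $|u|=1$ its logarithmic derivative is congruent to $n_z\,du/u$. Thus $|f_3(g\gamma)|\leq|\kappa|$, with equality exactly when $p\nmid n_z$ for the corresponding node.

Suppose that $p$ divides every $n_z$. We argue in the spirit of \cite{RT}. The dual graph of $\cY$ maps to the circle $\R/\ord(q_E)\Z$, with slope $n_z$ on the edge $z$, which has length $\ord(p)=1$. Since $p\nmid\ord(q_E)$, every loop has winding number divisible by $p$. So $Y\to E_\tau$ lifts to the covering $\mathbb G_m/q_E^{p\Z}$, and $\rH_1(Y,\F_p)\to E[p]$ is not surjective.

On the other hand, the components of $X_B$ are Galois conjugate and defined over an abelian extension of $F$, over which $\rho$ is irreducible. By (F2), the homology of each component therefore surjects onto $E[p]$. The same holds for $Y$, whose degree over a component is prime to $p$. This contradiction proves \eqref{kappa}.
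\end{proof}

\section{End of the proofs.}

\subsection{The period relation.}

Write $\Sigma=\{\tau_1,\dots,\tau_d\}$ and $J_k=\{\tau_1,\dots,\tau_k\}$. For $1\leq k<d$ we apply Proposition \ref{three} to the partitions $(J_k,\Sigma\setminus J_k,\varnothing)$ and $(J_{k-1},\Sigma\setminus J_k,\{\tau_k\})$. This gives
\[
N_1(J_k)\,N_3(\varnothing)=N_1(J_{k-1})\,N_3(\{\tau_k\}).
\]
Applying it once more to $(J_{d-1},\varnothing,\{\tau_d\})$, we obtain
\[
\frac{|\eta^2\cL|}{M(\Phi)}=N_1(\varnothing)N_2(\varnothing)N_3(\varnothing)\prod_{\tau\in\Sigma}\frac{N_3(\{\tau\})}{N_3(\varnothing)} .
\]
By \eqref{empty} and Proposition \ref{curve}, this reads
\[
|\cL|=\left|\frac{p^d\,\eta\,\Omega_E}{\pi^{3d}}\right|\cdot M(\Phi)^{4-d}\prod_{\tau\in\Sigma}\frac{M(\Phi^\tau)}{a(\Phi,\tau)\,a(\Phi^\tau,\tau)} .
\]
This holds for each of the $2^d$ CM types $\Phi$, and we multiply all these identities. Put $\mathbf M=\prod_\Phi M(\Phi)$. By \eqref{aM} we have $\prod_{\Phi,\tau}a(\Phi,\tau)=\mathbf M^2$. So the CM periods contribute $\mathbf M^{(4-d)+d-2-2}=1$. Since $\N(\gn)\sim p^d$, we conclude that
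\begin{equation}\label{main}
\frac{\N(\gn)\,L(\Ad,1)}{\pi^d\,\Omega_E}\sim\eta .
\end{equation}
With Proposition \ref{RT}, this is the formula of Theorem B.

Shimura's formula \cite{Sh} gives $\int\omega_f\wedge\ov\omega_f\sim\pi^{-d}\N(\gn)L(\Ad,1)$. Hence
\begin{equation}\label{pet}
\int\omega_f\wedge\ov\omega_f\sim\eta\,\Omega_E ,
\end{equation}
and Theorem A follows from (F3).

By the explicit Gross--Zagier formula \cite[Theorem 1.5]{CST}, $L'(E/K',1)$ is a $p$-adic unit times
\[
\mathrm{disc}(K')^{-1/2}\cdot\frac{\langle P,P\rangle_{K'}}{\deg}\int\omega_f\wedge\ov\omega_f ,
\]
where $\deg$ is the degree of the parametrization. Corollary C follows from (F2) and \eqref{pet}.

\subsection{Tamagawa factors.}

It remains to check that \eqref{main} is the formula of Bloch and Kato. The $p$-adic realization of $\Sym^2h^1(E)(2)$ contains the lattice $T=\Sym^2T_pE=\Ad(1)$. The groups $\rH^0(F,\Ad\otimes\Q_p/\Z_p)$ and $\rH^0(F,T\otimes\Q_p/\Z_p)$ vanish. Since $\rH^1_\rf(F,\Ad\otimes\Q_p)=0$ and the motive is critical, global duality gives $\rH^1_\rf(F,T\otimes\Q_p)=0$. By \cite{Fl}, the Tate--Shafarevich group of $T$ is dual to that of $\Ad$, so it has order $\eta$. The $p$-part of \cite[Conjecture 5.15]{BK} therefore states that
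\begin{equation}\label{bk}
L^{\gn}(\Ad,1)\sim\eta\,\mu_\infty\prod_{v\mid\gn}\mu_v\big(\rH^1_\rf(F_v,T)\big).
\end{equation}
The measures are defined by a basis of the determinant of the tangent space. This determinant is $\Lie(E)^{\otimes2}$, and we take the basis dual to $\omega^{\otimes 2}$. Powers of the discriminant of $F$ are $p$-adic units and can be ignored.

At a real place, let $\gamma_\pm$ generate the two eigenlines of complex conjugation in $\rH_1(E_\tau,\Z_{(p)})$. Let $\omega_\pm$ and $\omega'_\pm$ be their periods and quasi-periods. The invariants in the symmetric square are spanned by $\gamma_+^2$ and $\gamma_-^2$. Their covolume is $\omega_+\omega_-(\omega_+\omega'_--\omega_-\omega'_+)$, which is $\sim\pi\,\Omega_\tau$ by Legendre's relation. So $\mu_\infty\sim\pi^d\Omega_E$.

Let $v\mid\gn$ be prime to $p$. By {\bf (Mult)}, the inertia invariants of $T\otimes\Q_p/\Z_p$ are $\Q_p/\Z_p(2)$. Hence $\#\rH^1_\rf(F_v,T)\sim1-q_v^{-2}$.

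Let $v\mid p$. Then $T$ has graded pieces $\Z_p(2),\Z_p(1),\Z_p$. Let $T^+$ be the submodule formed by the first two. It has the same tangent space as $T$. A count of dimensions shows that $\rH^1_\rf(F_v,T)$ is the image of $\rH^1(F_v,T^+)$. The kernel of this map is generated by a class lifting a unit multiple of $q_E\in\rH^1(F_v,\Z_p(1))$. As $\rH^2(F_v,\Z_p(2))=0$ and $p\nmid\ord_v(q_E)$, we obtain an exact sequence
\[
0\to\rH^1(F_v,\Z_p(2))\to\rH^1_\rf(F_v,T)\to1+p\cO_{F_v}\to0 ,
\]
compatible with the exponential maps. The last group has measure $q_v^{-1}$. The first has measure $\sim1-q_v^{-2}$, by \cite[Theorem 4.2]{BK}.

Thus \eqref{bk} is equivalent to $L(\Ad,1)\sim p^{-d}\pi^d\,\eta\,\Omega_E$, which is \eqref{main}. This completes the proof of Theorem B. \qed

\end{document}
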